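\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{mthm2}{Second Main Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\x}{\times}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\par\nopagebreak}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Homotopy ruled symplectic $4$-manifolds are ruled}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed symplectic $4$-manifold with the oriented homotopy type of an irrational ruled surface is diffeomorphic to that surface. In particular, there is no exotic symplectic $T^2\x S^2$. We also show that a minimal symplectic $4$-manifold with $b_2^+>1$ and vanishing Euler characteristic and signature contains no rationally essential sphere with trivial normal bundle, even topologically. The proofs use pseudoholomorphic tori in finite covers, and $PU(N)$ instantons whose energy stays bounded as $N\to\infty$.
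\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a closed connected symplectic $4$-manifold with canonical class $K$. We call $X$ \emph{ruled} if it is an $S^2$-bundle over a surface, or a blow-up of one, and \emph{irrational} if the base has positive genus. Together with $\mathbb{CP}^2$, these are the manifolds of symplectic Kodaira dimension $-\infty$. We identify $H^2$ with $H_2$, and write $\chi$ and $\sigma$ for the Euler characteristic and the signature.

How much does the topology of $X$ know about its Kodaira dimension? When $X$ fibers smoothly over a manifold of lower dimension, a great deal can be read from the homology of its finite covers, by the work of Baykur \cite{Baykur}, Friedl and Vidussi \cite{FV}, and Li and Ni \cite{LN}. Those arguments use the fibration, and do not apply to other smooth structures. Indeed, many rational surfaces have exotic symplectic copies of nonnegative Kodaira dimension; see for instance \cite{AP}. Our first theorem says that irrational ruled surfaces have none.

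\begin{mthm}
Let $X$ be a closed symplectic $4$-manifold with $b_2^+(X)=1$, whose fundamental group is that of a closed orientable surface of positive genus. Then $X$ is ruled. In particular, a symplectic $4$-manifold with the oriented homotopy type of an irrational ruled surface is diffeomorphic to it.
\end{mthm}

\noindent For genus at least two this is immediate from Liu's theorem below. The new case is genus one, where $K^2=0$ on the minimal model. Here the cohomology ring does not suffice: the product of a circle with the $0$-surgery on a fibered knot has the cohomology ring of $T^2\x S^2$, and its Kodaira dimension is $-\infty$, $0$ or $1$, according to the genus of the knot. See \cite{AZ} for a discussion of fundamental groups when $b_2^+=1$. To our knowledge, it was not known whether $T^2\x S^2$ has an exotic symplectic copy.

When $b_2^+>1$, the adjunction inequality forbids smoothly embedded, rationally essential spheres of square zero. Topological ones usually abound, as in the K3 surface. We show that they disappear when $\chi=\sigma=0$, as is the case for all circle bundles and mapping tori.

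\begin{mthm2}
Let $X$ be a minimal closed symplectic $4$-manifold with $b_2^+(X)>1$ and $\chi(X)=\sigma(X)=0$. If an open subset $U\subset X$ is homeomorphic to $S^2\x\R^2$, then $H_2(U;\Q)\to H_2(X;\Q)$ is zero.
\end{mthm2}

\noindent This may be compared with McCarthy's theorem on spheres in a $3$-manifold $M$ for which $S^1\x M$ is symplectic \cite{McCarthy}.

We rely on the following two results. For $e\in H^2(X;\Z)$, let $\mathfrak{s}_e$ be the canonical spin$^c$ structure twisted by $e$, and let $\Gr(e)$ be Taubes' Gromov invariant. Given a compatible almost complex structure $J$, call $e$ \emph{effective} if it is a nonnegative integral combination of classes of $J$-holomorphic curves.

\begin{theorem}[Liu \cite{Liu}, Ohta--Ono \cite{OO}]\label{liu}
A minimal symplectic $4$-manifold with $K^2<0$ or $K\cdot[\omega]<0$ is $\mathbb{CP}^2$ or ruled.
\end{theorem}

\begin{theorem}[Taubes \cite{Taubes}, Li--Liu \cite{LL1,LL2}]\label{taubes}
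Let $X$ be minimal.
\begin{enumerate}
\item[(a)] If $e$ or $K-e$ is not effective, then for the metric defined by $\omega$ and $J$, and a suitable perturbation, the Seiberg--Witten equations for $\mathfrak{s}_e$ have no solution. If $b_2^+>1$, the Seiberg--Witten invariant of $\mathfrak{s}_0$ is $\pm1$, and $K$ is effective.
\item[(b)] Suppose that $b_1=2$ and $b_2^+=1$, and let $F$ be the product of a basis of $H^1(X;\Z)$. There is a sign $\epsilon$ such that, whenever $e^2=K\cdot e$,
\[ \Gr(e)-\Gr(K-e)=\epsilon\,(e-K/2)\cdot F .\]
\end{enumerate}
\end{theorem}

In Section~\ref{tori} we combine part (b) with a count of tori in finite covers to prove the next proposition. If $X$ is homeomorphic to $T^2\x S^2$, then $F$ is the class of the sphere. We orient it so that $\omega(F)>0$, and let $S$ be the class with $S^2=0$ and $S\cdot F=1$.

\begin{proposition}\label{section}
If a symplectic $4$-manifold is homeomorphic to $T^2\x S^2$, its canonical class is not $kS$ for any $k\ge0$.
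\end{proposition}

Let us deduce the Main Theorem. Suppose that $X$ is not ruled. We may blow it down to a minimal manifold. If $h$ is the genus, then $K^2=9-8h-b_2^-$. Since $H^2(\pi_1X)$ injects into $H^2(X)$, there is a nonzero class of square zero, so $b_2^-\ge1$. By Theorem~\ref{liu} we have $h=b_2^-=1$, so $\chi=\sigma=K^2=0$, and $K\cdot[\omega]\ge0$. These properties pass to finite covers. The kernel of the surjection $H_2(X)\to H_2(\Z^2)$ is generated by $F$, and $F^2=0$. So $w_2(X)$ comes from $H^2(\Z^2;\Z/2)$, and after passing to a double cover we may assume that $X$ is spin. A closed smooth spin $4$-manifold with $\pi_1=\Z^2$ and $\chi=0$ is homeomorphic to $T^2\x S^2$ \cite{Hillman,HKT}. Now $K$ is a nonnegative multiple of $S$ or of $F$, and Proposition~\ref{section} leaves only $K=mF$ with $m>0$.

By Theorem~\ref{taubes}(b), $\Gr(K)=1$. So $K$ is represented by disjoint embedded symplectic surfaces, possibly with multiplicities, which have nonnegative squares by minimality. As $K^2=0$, they are tori in multiples of the class $F$. Let $T$ be one of them. Since $[T]$ maps to zero in $H_2(\Z^2)$, the torus $T$ lifts to an infinite cyclic cover of $X$. So does a topologically embedded copy of $S^2\x D^2$ in the class $F$, and a deck transformation moves the two lifts apart. Hence some finite cyclic cover contains a lift of $T$ and, away from it, an open set $U\cong S^2\x\R^2$ on whose core $\omega$ is nonzero.

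Take the symplectic sum \cite{Gompf} of this cover with $T^4$, along $T$ and $T^2\x\mathrm{pt}$. The result is minimal \cite{Usher}. It has $\chi=\sigma=0$ and $b_1\geq4$, so $b_2^+\ge3$. It still contains $U$, with the same symplectic form. This contradicts the Second Main Theorem, so $X$ is ruled. The last assertion follows because the diffeomorphism type of a ruled surface is determined by $b_1$ and the intersection form.

\smallskip
The Second Main Theorem comes from an existence theorem for instantons of large rank, Theorem~\ref{instantons}. Its proof uses the monopole cobordism of Pidstrigach--Tyurin \cite{PT} and Feehan--Leness \cite{FL}, whose higher rank versions were studied by Zentner \cite{Zentner} and, on algebraic surfaces, by Mochizuki \cite{Mochizuki}. Cutting down moduli spaces by harmonic spinors is also an idea of Pidstrigach and Tyurin, and our perturbations are modeled on those of Kronheimer \cite{Kronheimer}. A general relation between higher rank instantons and Seiberg--Witten invariants was predicted by Mari\~no and Moore \cite{MM}. We do not need that relation. Instead, we choose the bundles so that only one Seiberg--Witten class contributes and no gluing of bubbles is required.

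We prove Proposition~\ref{section} first. We then construct the instantons, and finally show that they cannot coexist with a topological sphere.

\section{Proofs}

\subsection{Tori in finite covers.}\label{tori} \

We prove Proposition~\ref{section}. Suppose that $K=kS$ with $k\ge0$. Each finite index subgroup $\Lambda\subset\Z^2$ gives a cover $X_\Lambda$, again homeomorphic to $T^2\x S^2$. Its class $F_\Lambda$ projects to $F$, and $S_\Lambda$ is the pull-back of $S$. So its canonical class is $kS_\Lambda$, with the same $k$. Put
\[ Z_\Lambda(z)=\sum_{n\ge0}\Gr_{X_\Lambda}(nS_\Lambda)\,z^n=\frac{\Delta_\Lambda(z)}{(1-z)^2}. \]
By Theorem~\ref{taubes}(b), the coefficient of $z^n$ in $Z_\Lambda$ is $\epsilon(n-k/2)$ for $n>k$, and $1+\epsilon k/2$ for $n=k$. Hence $\Delta_\Lambda$ is a monic integral polynomial of degree $k+2$, with
\begin{equation}\label{one}
\Delta_\Lambda(0)=1,\qquad \Delta_\Lambda(1)=\pm1 .
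\end{equation}
Write $\Delta_\Lambda=\prod(1-\alpha z)$, where $\alpha$ runs over a multiset $\mathcal{E}(\Lambda)$ of $k+2\geq 2$ algebraic units. Then $\log Z_\Lambda=\sum p_n(\Lambda)z^n/n$, where $p_n(\Lambda)=2-\sum\alpha^n$.

Let $\Phi_n(\Lambda)$ be the genus one Ruan--Tian invariant of $X_\Lambda$ in the class $nS_\Lambda$. It is the count of perturbed holomorphic tori with a marked point on a $2$-cycle $\beta$, divided by $nS_\Lambda\cdot\beta$. The components of a curve counted by $\Gr(nS_\Lambda)$ are disjoint and have nonnegative squares, so they are tori in multiples of $S_\Lambda$. The theorem of Ionel and Parker \cite[\S4]{IP} therefore gives
\[ \log Z_\Lambda=\sum_{d,m\ge1}\Phi_d(\Lambda)\,\text{\rm m\"ob}(m)\,z^{dm}, \]
where m\"ob is the M\"obius function.

A torus in the class $nS_\Lambda$ has degree $n$ over $\R^2/\Lambda$. So it lifts to $X_{\Lambda'}$ for exactly one subgroup $\Lambda'\subset\Lambda$ of index $n$. It has $n$ such lifts, all in the class $S_{\Lambda'}$. A lift has the same linearized operator as its projection, so we may compute in $X_{\Lambda'}$ with the pull-backs of $\beta$ and of generic perturbation data. This shows that
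\[ n\Phi_n=\mathsf{T}(n)\Phi_1,\qquad\text{where }\ (\mathsf{T}(n)f)(\Lambda)=\sum_{[\Lambda:\Lambda']=n}f(\Lambda'). \]

The $\mathsf{T}(n)$ are the Hecke operators \cite[VII.5]{Serre}. They are multiplicative in coprime arguments. If $q$ is prime and $(\mathsf{R}f)(\Lambda)=f(q\Lambda)$, they satisfy
\[ \mathsf{T}(q^{j+2})+q\mathsf{R}\,\mathsf{T}(q^j)=\mathsf{T}(q)\mathsf{T}(q^{j+1})\qquad(j\ge-1), \]
with $\mathsf{T}(q^{-1})=0$. The formulas above give $p_n=\mathsf{P}(n)\Phi_1$, where $\mathsf{P}$ is multiplicative and $\mathsf{P}(q^j)=\mathsf{T}(q^j)-q\mathsf{T}(q^{j-1})$. So the $\mathsf{P}(q^j)$ obey the same recursion for $j\geq0$, and for all $n\ge1$ we get
\[ p_{q^2n}(\Lambda)+q\,p_n(q\Lambda)=\sum_{[\Lambda:\Lambda']=q}p_{qn}(\Lambda'). \]
The constant terms $2$ cancel. A finite multiset of nonzero numbers is determined by its power sums. Hence each element of $\mathcal{E}(q\Lambda)$ is the $q$-th power of an element of $\mathcal{E}(\Lambda')$, for some $\Lambda'\subset\Lambda$. By induction on the number of prime factors of $n$, each element of $\mathcal{E}(n\Z^2)$ is the $n$-th power of an algebraic unit of degree at most $k+2$.

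Take $n=\prod_{j=1}^{k+2}(2^j-1)$. Modulo a prime above $2$ in the ring of algebraic integers, all such $n$-th powers equal $1$. So $\Delta_{n\Z^2}(1)$ is even, contradicting \eqref{one}. \qed

\subsection{Instantons of large rank and bounded energy.} \

A subscript $0$ will denote the trace-free part of an endomorphism. Endomorphisms are measured in the Hilbert--Schmidt norm $|a|^2=\tr a^*a$. A unitary connection $A$ is an \emph{instanton} if $F^+_{A,0}=0$. Call a metric \emph{good} if no nonzero rational class has an anti-self-dual harmonic representative. When $b_2^+>1$, good metrics are dense, and any two are joined by a path of good metrics \cite[\S4.3]{DK}. For a good metric, an instanton whose first Chern class is primitive modulo torsion is irreducible, since all its parallel summands have the same value of $c_1/\mathrm{rank}$ in rational cohomology.

\begin{theorem}\label{instantons}
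Let $X$ be as in the Second Main Theorem, and let $B\in H_2(X;\Q)$ be nonzero. There is an integral class $c$ with $c\cdot B\ne0$ such that, for every $N\ge2$ and every good metric, some rank $N$ bundle with $c_1=c$ carries an instanton with
\[ \|F_{A,0}\|_{L^2}^2\le4\pi^2|c^2| .\]
\end{theorem}

The proof occupies the rest of this subsection.

\step{The choice of $c$.}

Perturb $\omega$ so that it is nonzero on every nonzero rational class, and fix a generic compatible $J$. The associated metric is good. Since $X$ is minimal and $J$ is generic, irreducible $J$-curves have nonnegative squares, so effective classes intersect nonnegatively. Let $\B$ be the set of classes $e$ such that both $e$ and $K-e$ are effective. It is finite by Gromov compactness, and it contains $0$ and $K$. For $e,e'\in\B$ we have $0\le e\cdot e'\le K^2=0$.

As $\sigma=0$, the image of $\B$ in $H^2(X;\Z)/\text{torsion}$ therefore lies in a primitive sublattice $I$ with $I=I^\perp$, of rank $b_2^+\ge2$. Choose a surjection $\ell\colon I\to\Z$ which is positive on $\B\setminus\{0\}$. This is possible because $\omega$ is positive there. We also arrange that $\ell(B)\ne0$ if $B\in I\otimes\Q$, and that $\ell$ is not proportional to the pairing with $B$ otherwise. Extend $\ell$ to a class $c'$, and put $c=c'+f$ with $f\in I$. Then
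\[ c^2+K\cdot c=c'^2+K\cdot c'+2\ell(f), \]
and $c'^2+K\cdot c'$ is even. So we can choose $f$ so that $c\cdot B\neq0$ and
\begin{equation}\label{c}
c^2+K\cdot c=-2,\qquad c\cdot e>0\ \text{ for } e\in\B\setminus\{0\}.
\end{equation}
For every $e\in\B$, the class $c-e$ is primitive, because it restricts to $\ell$ on $I$.

\step{The equations.}

Let $W^\pm$ be the spinor bundles of $\mathfrak{s}_0$, with a fixed spin$^c$ connection. A unitary connection $A$ on a bundle $E$ gives a Dirac operator $D_A$ on $W^+\otimes E$. Since $\chi+\sigma=0$, its complex index is $\mathrm{ch}_2(E)-K\cdot c_1(E)/2$. For $\phi\in W^+\otimes E$, define $\mu(\phi)\in\Lambda^+\otimes\mathfrak{u}(E)$ by $\langle\mu(\phi),f\rangle=\langle f\cdot\phi,\phi\rangle$, where the dot is Clifford multiplication. If $\phi=(\alpha,\beta)$, the components of $\mu(\phi)$ are nonzero multiples of $\alpha\alpha^*-\beta\beta^*$ and $\alpha\beta^*$. In rank at least two, it follows that $|\mu(\phi)_0|\ge\text{const}\,|\phi|^2$.

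Fix $N\ge2$, a connection $\theta$ on the line bundle with Chern class $c$, and bundle maps $b_1,\dots,b_{N-1}\colon W^+\to W^-$. A \emph{configuration of level $n\ge0$} consists of the following data.
\begin{itemize}
\item A unitary connection $A$ with determinant $\theta$, on the rank $N$ bundle $E$ with $c_1=c$ and $c_2=-n$.
\item Sections $\psi_1,\dots,\psi_{N-1}$ of $W^+\otimes E$, each of $L^2$ norm one.
\item A real number $t\ge0$.
\end{itemize}
Connections and sections are of Sobolev class $L^8_1$, hence continuous. We put $\phi=t\psi_1$, and consider the equations
\begin{equation}\label{eq}
F^+_{A,0}=\mu(\phi)_0+q_0,\qquad (D_A+b_j)\psi_j=q_j\quad(1\le j\le N-1),
\end{equation}
where $q=(q_0,\dots,q_{N-1})$ is a perturbation.

The gauge group is the product of the group of determinant one automorphisms of $E$ with the torus $U(1)^{N-1}$, which rotates the $\psi_j$. A central subgroup $\Z/N$ acts trivially, and we divide by it. Then the stabilizer of a configuration is trivial unless the configuration is \emph{split}. This means that $E$ has a nontrivial parallel orthogonal splitting with each $\psi_j$ lying in one summand.

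We say that configurations \emph{converge weakly} if their spinors are uniformly bounded and they converge in $C^0_{loc}$, up to gauge, outside a finite set. The level may change in the limit.

\begin{lemma}\label{compact}
A sequence of solutions of \eqref{eq}, with $q$ uniformly bounded, has a weakly convergent subsequence of constant level. The level of the limit is at least as large. If the perturbations converge almost everywhere, the limit solves the limiting equations, and the convergence is strong when the level is unchanged.
\end{lemma}

\begin{proof}
The Weitzenb\"ock formula reads
\begin{equation}\label{weitz}
\|D_A\phi\|^2=\|\nabla_A\phi\|^2+\langle F^+_{A,0},\mu(\phi)_0\rangle+O(\|\phi\|^2).
\end{equation}
It gives $t^4\le Ct^2$, so $t$ is bounded. Now test the Weitzenb\"ock identity against $|\phi|^{2k}\phi$ instead of $\phi$. The term $|\mu(\phi)_0|^2|\phi|^{2k}$ has a favorable sign, and $|D_A\phi|\le C(t+|\phi|)$. So Kato's inequality and Moser iteration bound $\sup|\phi|$. Hence $F^+_{A}$ is uniformly bounded, and the same iteration bounds all the $\psi_j$. The Chern--Weil formula
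\begin{equation}\label{energy}
\|F_{A,0}\|^2=2\|F^+_{A,0}\|^2-8\pi^2\Big(n+\frac{N-1}{2N}\,c^2\Big)
\end{equation}
now bounds both the energy and $n$.

The assertions about connections follow from Uhlenbeck's compactness and removable singularity theorems, applied as in \cite[\S3]{Kronheimer}. In particular, the gain in level is the energy lost in bubbles, divided by $8\pi^2$. The spinors converge away from the bubbles by elliptic estimates. Being bounded, they keep their $L^2$ norms in the limit, and satisfy their equations across the bubble points.
\end{proof}

The same lemma and terminology apply to \emph{pairs} $(A,\phi)$, for which we forget $\psi_2,\dots,\psi_{N-1}$. Along a weakly convergent sequence, parallel subbundles converge after passing to a subsequence. Their first Chern classes are eventually that of the limit, since these are determined outside finitely many balls.

\step{Perturbations.}

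Call a perturbation $q$ \emph{admissible} if it has the following properties.
\begin{itemize}
\item It is defined on configurations of all levels, gauge equivariant, and uniformly bounded.
\item It is smooth as a map from $C^0$ to $L^\infty$.
\item It takes weak convergence to convergence almost everywhere.
\end{itemize}
Admissible real valued functions are defined in the same way. With an admissible perturbation, \eqref{eq} is a Fredholm problem modulo gauge, because $L^8_1\subset C^0$ is compact.

Here is a supply of examples. Fix an auxiliary metric of volume one. For almost all points $x,y_1,\dots,y_k$, any two of them are joined by a unique minimal geodesic. Record $t$, the holonomies around the triangles $xy_iy_j$, and the parallel transports to $x$ of the spinors at the $y_i$. Apply to these data a smooth, compactly supported, equivariant map, which may depend on $x$ and the $y_i$, and integrate over the $y_i$. This defines a perturbation $q(x)$. Using an invariant real valued map and integrating over $x$ as well, we get a function. Both are admissible by dominated convergence, since almost all of these geodesics avoid a given finite set.

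These data, for dense $y_i$, determine a configuration up to gauge. This has two consequences. First, countably many of our functions separate gauge orbits of all levels. So for two disjoint, gauge invariant, weakly compact sets, there is an admissible function with values in $[0,1]$ which is $1$ near the first set and $0$ near the second.

Second, for each $x$, finitely many $y_i$ suffice to make the stabilizer of the data equal to that of the configuration. Any vector at $x$ fixed by this stabilizer is then the value of an equivariant map. Localizing near $(x,y_1,\dots,y_k)$, we see that the values of our perturbations are $L^8$-dense in the sections fixed by the stabilizer. Form a Banach space of rapidly convergent sums from a countable dense family of them. By the Sard--Smale theorem, after adding a generic element of this space, the solutions with a given stabilizer are cut out transversally among the configurations with that stabilizer. The same holds along $t=0$, and in generic paths.

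\step{A count of instantons.}

Set $t=0$, and take a good metric and a small generic $q$. As $c$ is primitive, Lemma~\ref{compact} shows that no solution is split. Since $\mathrm{ch}_2(E)=c^2/2+n$, the moduli space of level $n$ has dimension
\begin{equation}\label{dim}
2\big(c^2-2N\mathrm{ch}_2(E)\big)+2(N-1)\big(\mathrm{ch}_2(E)-\tfrac12K\cdot c-1\big)=-2(N+1)n,
\end{equation}
by \eqref{c}. So it is empty for $n>0$, and hence finite for $n=0$. Let $\iota_N\in\Z/2$ be its number of points.

The levels $n>0$ are also empty in generic paths. So $\iota_N$ does not depend on the good metric, on $\theta$, on the $b_j$, or on the small perturbation. In rank one there is a single configuration, and we put $\iota_1=1$. We will prove that
\begin{equation}\label{induct}
\iota_N=\iota_{N-1}.
\end{equation}
This implies Theorem~\ref{instantons}: solutions exist for all small generic $q$, and as $q\to0$ they converge weakly to an instanton, whose energy is bounded by \eqref{energy}.

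\step{Removing reducibles.}

From now on we use the metric defined by $\omega$ and $J$, and take $b_1=0$. For a pair $(A,\phi)$, let $E_\phi$ be the smallest parallel subbundle of $E$ with $\phi\in\Gamma(W^+\otimes E_\phi)$, and let $\rho$ be its rank. We want to eliminate as many solutions with $0<\rho<N$ as possible.

Call a form $\eta\in i\Omega^+$ \emph{clear} if no positive multiple of its harmonic part is $i$ times the self-dual part of a rational class. As $b_2^+>1$, generic forms are clear.

Suppose that $E=L\oplus V$ is a parallel splitting with $L$ a line bundle, that $\phi$ lies in $L$, and that $\Pi$ is the projection to $L$. The equations $D_A\phi=0$ and $F^+_{A,0}=\mu(\phi)_0+\Pi_0\otimes\eta$ then say that $A_V$ is an instanton with determinant $\theta\otimes A_L^{-1}$, and that
\begin{equation}\label{sw}
D_{A_L}\phi=0,\qquad F^+_{A_L}=\tfrac{N-1}{N}\big(\mu(\phi)+\eta\big)+\tfrac1NF^+_\theta .
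\end{equation}
After rescaling $\phi$, these are the Seiberg--Witten equations for $\mathfrak{s}_e$, where $e=c_1(L)$, with an arbitrary perturbation.

For each $e\in\B$, fix a generic clear form $\eta_e$. Then \eqref{sw} has finitely many solutions up to gauge, all regular and with $\phi\neq0$. Call a pair \emph{basic} if it arises from one of these solutions and an instanton $A_V$. Such an $A_V$ is irreducible, because $c-e$ is primitive.

\begin{proposition}\label{remove}
There is an admissible perturbation $p=p(A,\phi)$, vanishing when $\phi=0$, such that the solutions of
\begin{equation}\label{pairs}
F^+_{A,0}=\mu(\phi)_0+p,\qquad D_A\phi=0
\end{equation}
with $0<\rho<N$ are exactly the basic pairs. On pairs with $\rho=1$ which are weakly close to a basic pair of class $e$, we have $p=\Pi_0\otimes\eta_e$.
\end{proposition}

\begin{proof}
We first need an admissible substitute for the projection $\Pi$ to $E_\phi$. For an endomorphism $a$ of $E$, let $Ma(x)$ be the average over $y\in X$ of the parallel transport of $a(y)$ to $x$ along the minimal geodesic. Put
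\[ H=\sum_{j\ge1}2^{-j}M^j(\tr_{W^+}\phi\phi^*). \]
This is a nonnegative endomorphism whose image is $E_\phi$ at every point. If $\vartheta$ is a smooth bounded function, then $\vartheta(H)$ is admissible. Let $h_k(A,\phi)$ be the average over $X$ of the $k$-th largest eigenvalue of $H$. It is weakly continuous, and it is positive exactly when $\rho\ge k$. Since $H\ge\frac12MH$,
\begin{equation}\label{gap}
H\ge\tfrac12h_k\Pi\qquad\text{when }\rho=k.
\end{equation}

We build $p$ as a sum of terms $\vartheta(H)_0\otimes\eta$ with $\vartheta(0)=0$, each multiplied by an admissible function. Such terms act by scalars on $E_\phi^\perp$. Suppose that $1\le k<N$, and that $p$ has the required properties among pairs with $\rho<k$. For $k=1$ we start with $p=0$. Let $\CC$ be the set of classes $c_1(E_\phi)$ of solutions of \eqref{pairs} with $\rho=k$, enlarged by $\B$ if $k=1$. It is finite by Lemma~\ref{compact}.

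For $e\in\CC$, a clear form $\eta_e$, and $s\in[0,1]$, let $Y_e(s)$ be the set of pairs with the following property. There is a parallel subbundle $E'\supset E_\phi$ of rank $k$ and class $e$, with projection $\Pi'$, such that
\[ F^+_{A,0}=\mu(\phi)_0+p+s\,\Pi'_0\otimes\eta_e,\qquad D_A\phi=0. \]
If $k=1$ and $e\in\B$, we use the form $\eta_e$ already fixed, so that $Y_e(1)$ consists of the basic pairs of class $e$. In all other cases we can choose $\eta_e$ so that $Y_e(1)$ is empty. Emptiness is an open condition, by Lemma~\ref{compact}, so to prove this we may ignore clearness. For $k=1$ it is Theorem~\ref{taubes}(a).

For $k\ge2$, take $\eta_e=i\tau\omega$, and suppose that solutions exist as $\tau\to\infty$. The inner product of $F^+_{A,0}$ with $\Pi'_0\otimes i\omega$ depends only on $e$, by Chern--Weil theory. Pairing the curvature equation with $F^+_{A,0}$ and using \eqref{weitz}, we get
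\[ \|F^+_{A,0}\|^2\le C(\|\phi\|^2+\tau). \]
On the other hand, $\|\phi\|^2\le C\|\mu(\phi)_0\|\le C(\|F^+_{A,0}\|+\tau)$. So $\|F^+_{A,0}\|^2=O(\tau)$, and $\tau^{-1}\mu(\phi)_0+\Pi'_0\otimes i\omega$ tends to zero in $L^2$. Both $\mu(\phi)$ and $\Pi'$ vanish on $E'^\perp\ne0$, so we may drop the subscripts $0$. But the $\omega$-component of $\mu(\phi)$ is a multiple of $\alpha\alpha^*-\beta\beta^*$, which has at most one eigenvalue of each sign, while $\Pi'$ has rank at least two. This is a contradiction.

The set $Y_e=\bigcup_sY_e(s)$ is weakly compact. We claim that $\rho=k$ on it. Otherwise, $E'\cap E_\phi^\perp$ and $E'^\perp$ are nonzero parallel subbundles whose self-dual curvatures are scalar and differ by $s\eta_e$. Since $\eta_e$ is clear, $s=0$. So we have a solution of \eqref{pairs} with $\rho<k$ for which $E_\phi^\perp$ is reducible. But such a solution is an instanton or a basic pair, and in both cases $E_\phi^\perp$ is irreducible. This proves the claim.

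Hence there is $\delta>0$ with $h_k\ge4\delta$ on every $Y_e$. Choose $\vartheta$ with $\vartheta(0)=0$ and $\vartheta=1$ on $[\delta,\infty)$. By \eqref{gap}, $\vartheta(H)=\Pi$ whenever $\rho=k$ and $h_k\ge2\delta$. Let $Z$ be the weakly compact set of pairs with $\rho\le k$ which satisfy
\[ F^+_{A,0}=\mu(\phi)_0+p+\sum_{e\in\CC}s_e\,\vartheta(H)_0\otimes\eta_e,\qquad D_A\phi=0 \]
for some $s_e\in[0,1]$. The subset $Z_e\subset Z$ where $h_k\le2\delta$ or $c_1(E_\phi)\ne e$ is weakly compact and disjoint from $Y_e$. Choose an admissible function $\beta_e(A,\phi)\in[0,1]$ which is $1$ near $Y_e$ and $0$ near $Z_e$. Replace $p$ by
\[ p+\sum_{e\in\CC}\beta_e\,\vartheta(H)_0\otimes\eta_e . \]

A solution of the new equations with $\rho\le k$ lies in $Z$. If it has $h_k>2\delta$ and class $e\in\CC$, then all cutoffs other than $\beta_e$ vanish at it, so it lies in $Y_e$. Thus $\beta_e=1$, and it lies in $Y_e(1)$. Otherwise all the cutoffs vanish. It is then an old solution which lies in no $Y_e$, so it has $\rho<k$. Conversely, the points of the sets $Y_e(1)$ and the old solutions with $\rho<k$ solve the new equations, and $p$ is unchanged near the latter. This completes the inductive step.
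\end{proof}

\step{Finishing the proof.}

The finitely many operators $D_{A_L}$ which occur in basic pairs have index zero. Choose $b\colon W^+\to W^-$ so that all the $D_{A_L}+b$ are invertible. This is a generic condition: by unique continuation, nonzero elements of the kernel and cokernel pair nontrivially under some bundle map, and a small such perturbation lowers the dimension of the kernel. Put $b_2=\dots=b_{N-1}=b$. We now consider \eqref{eq} for all $t\ge0$, with $q=(p,0,\dots,0)+q'$, where $q'$ is small and generic.

When $q'=0$, a split solution has $t>0$, and its pair is basic by Proposition~\ref{remove}. Its splitting is $L\oplus V$, since $V$ is irreducible and not isomorphic to $L$. By the choice of $b$, the spinors $\psi_2,\dots,\psi_{N-1}$ lie in $V$. By Lemma~\ref{compact}, every split solution for small $q'$ is weakly close to one of these, and has the same form.

Among split configurations of this form near the solution set, the equations for $q'=0$ decouple. They consist of \eqref{sw}, together with the equations \eqref{eq} for $V$, in rank $N-1$ and with $t=0$. We have $c_1(V)=c-e$ and $\mathrm{ch}_2(V)=c^2/2+n$. As $e^2=K\cdot e=0$, the expected dimension is
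\begin{multline*}
2\big((c-e)^2-2(N-1)\mathrm{ch}_2(V)\big)+2(N-2)\big(\mathrm{ch}_2(V)-\tfrac12K\cdot c-1\big)\\
=-4\,c\cdot e-2Nn .
\end{multline*}
By \eqref{c}, this is negative unless $e=0$ and $n=0$. (If $N=2$, then $n=-c\cdot e$, which forces the same conclusion.)

So for generic $q'$ there are finitely many split solutions. They all have $e=0$ and $n=0$, and they are regular among split configurations. The other values of $(e,n)$ are also absent in generic paths. We can therefore count the split solutions modulo $2$ with a perturbation of the equations for $V$ alone. The count is the Seiberg--Witten invariant of $\mathfrak{s}_0$ times $\iota_{N-1}$, which is $\iota_{N-1}$.

By \eqref{dim}, the solutions which are not split form a manifold of dimension $1-2(N+1)n$. So they all have level $0$, and they form a $1$-manifold $\mathcal{M}$ whose boundary, at $t=0$, has $\iota_N$ points modulo $2$. There are no solutions of positive level at all. Hence, by Lemma~\ref{compact}, $\mathcal{M}$ is compactified in the strong topology by adding the split solutions.

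The stabilizer of a split solution is a circle. It acts with weights $\pm1$ on the directions normal to the split configurations. These are the off-diagonal part of $A$, the $V$-component of $\psi_1$, and the $L$-components of the other $\psi_j$. Since the split problem has index $0$ and $\dim\mathcal{M}=1$, the normal problem has real index $2$. So the Kuranishi model is a circle equivariant map $\C^{r+1}\to\C^r$, for the scalar actions and some $r\geq0$. On a generic small sphere, its zeros modulo the circle are those of a transverse section of $\mathcal{O}(1)^{\oplus r}$ over $\mathbb{CP}^r$, and their number is odd.

Cutting $\mathcal{M}$ along these spheres leaves a compact $1$-manifold with $\iota_N+\iota_{N-1}$ boundary points modulo $2$. This proves \eqref{induct}, and with it Theorem~\ref{instantons}. \qed

\subsection{The proof of the Second Main Theorem.} \

We will turn the instantons into unitary matrices which violate the following lemma. The obstruction is a relative of the winding number invariant of almost commuting matrices \cite{EL}.

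\begin{lemma}\label{matrices}
Fix $g\ge0$, $C>0$, and a nonzero integer $m$. For large $N$, there are no $U_1,\dots,U_{2g}\in U(N)$ with $|U_i-1|\le C$ and
\[ [U_1,U_2]\cdots[U_{2g-1},U_{2g}]=e^{2\pi im/N}. \]
\end{lemma}

\begin{proof}
Suppose that they exist for arbitrarily large $N$. Put $a_i=U_i-1$, so that $U_i^{-1}=1+a_i^*$, and fix $0<\varepsilon<1$. Let $V_0\subset\C^N$ be spanned by the left and right singular vectors of the $a_i$ with singular values above $\varepsilon$. Then $\dim V_0\le4gC^2/\varepsilon^2$. Put
\[ V_{k+1}=V_k+\sum_i(a_iV_k+a_i^*V_k), \]
and let $Q_k$ be the projection to $V_{k+1}\cap V_k^\perp$. Since
\[ \sum_k\sum_i\big(|a_iQ_k|^2+|a_i^*Q_k|^2\big)\le4gC^2, \]
there is some $k\le4gC^2/\varepsilon^2$ for which all $|a_iQ_k|$ and $|a_i^*Q_k|$ are at most $\varepsilon$.

Let $P$ be the projection to $V_{k+1}$, and put $R=1-P$. The rank of $P$ is bounded independently of $N$. The operator norms of $Ra_i$ and $Ra_i^*$ are at most $\varepsilon$. Also $Ra_iP=Ra_iQ_k$, and likewise for $a_i^*$, so $|Ra_iP|$ and $|Pa_iR|$ are at most $\varepsilon$.

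Let $w$ be the product of the commutators. Then $w-1$ is the sum of the terms $a_{2j-1}a_{2j}-a_{2j}a_{2j-1}$ and of a fixed polynomial in the $a_i$ and $a_i^*$, all of whose monomials have degree at least three. For such a monomial $u$ we have $\tr(RuR)=O(\varepsilon)$. To see this, use the Hilbert--Schmidt norm for the second and third factors, and the operator norm for the others. For the quadratic terms,
\[ \tr R(a_1a_2-a_2a_1)R=\tr(Ra_1Pa_2R)-\tr(Ra_2Pa_1R)=O(\varepsilon^2). \]
So $\tr R(w-1)R=O(\varepsilon)$, with a constant depending only on $g$ and $C$. But this trace equals $(N-\operatorname{rank}P)(e^{2\pi im/N}-1)$, which tends to $2\pi im$. For small $\varepsilon$ this is a contradiction.
\end{proof}

Now suppose that $U\subset X$ is homeomorphic to $S^2\x\R^2$, and that its core has nonzero class $B\in H_2(X;\Q)$.

\step{A smooth surface.}

Represent the generator of $H_2(U)$ by a smooth connected closed surface $\Sigma\subset U$. Since $U$ is simply connected and is the interior of a compact topological manifold, $\pi_1(U\setminus\Sigma)$ is generated by finitely many conjugates of the meridian. Attaching a tube to $\Sigma$ along a suitable arc adds the relation that a given conjugate equals the meridian \cite{Boyle}. So we may assume that $\pi_1(U\setminus\Sigma)$ is cyclic and generated by the meridian.

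The normal bundle of $\Sigma$ is trivial, and we can choose its framing so that the push-off of $\Sigma$ induces the trivial map to this cyclic group. Thus there is a tubular neighborhood $\Sigma\x D^2\subset X$ in which every loop on $\Sigma\x\{3/4\}$ is null-homotopic in the complement of $\Sigma\x\{|z|<2/3\}$.

Let $\gamma_1,\dots,\gamma_{2g}$ be standard generators of $\pi_1(\Sigma)$. The loop $\gamma_i\x\{0\}$ bounds a singular disk $D_i$, made of the annulus $\gamma_i\x[0,3/4]$ and such a null-homotopy.

\step{Stretching the normal directions.}

For $\lambda\ge1$, take a metric on $X$ which is independent of $\lambda$ outside $\Sigma\x\{|z|<1/2\}$, and which equals $g_\Sigma+r_\lambda(z)^2|dz|^2$ on $\Sigma\x D^2$. Here $r_\lambda=\lambda$ for $|z|\le1/4$, and $r_\lambda=1$ for $|z|\ge1/2$.

Let $c$ be given by Theorem~\ref{instantons}. For each $N$, apply that theorem to a good metric within a factor two of this one. Write $\Omega=F_{A,0}$ for the trace-free curvature of the resulting instanton. Below, norms and integrals refer to a fixed metric, and the constants $C$ are independent of both $N$ and $\lambda$.

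On $\Sigma\x D^2$, the stretched metric weights the component $\Omega_\Sigma$ along $\Sigma$ by $r_\lambda^2$ in the energy, and the mixed components $\Omega_{\rm mix}$ by $1$. Hence
\[ \lambda^2\int_{\Sigma\x\{|z|\le1/4\}}|\Omega_\Sigma|^2+\int_{\Sigma\x D^2}|\Omega_{\rm mix}|^2+\int_{X\setminus\Sigma\x\{|z|<1/2\}}|\Omega|^2\le C. \]

Choose finitely many vector fields $v_l$ which span $TX$ everywhere, and which on $\Sigma\x\{|z|<7/8\}$ are either pulled back from $\Sigma$ or are constant fields on the disk. For small $u=(u_l)$, let $f_u$ be the time one flow of $\sum u_lv_l$. For each $x$, the map $u\mapsto f_u(x)$ is a submersion. Moreover, only $\Omega_{\rm mix}$ contributes to the restriction of $\Omega$ to the part of $f_u(D_i)$ where $|z|<1/2$. Averaging over $u$ and using the Cauchy--Schwarz inequality, we find a value of $u$ with
\[ \lambda\int_{f_u(\Sigma\x0)}|\Omega|+\sum_i\int_{f_u(D_i)}|\Omega|\le C, \]
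where $\Omega$ is restricted to the surface in question.

The holonomy around the boundary of a disk differs from the scalar $\exp(-\frac1N\int\tr F_A)$ by at most $\int|\Omega|$. So after multiplying the holonomies along the loops $f_u(\gamma_i\x0)$ by scalars, we obtain $U_i\in U(N)$ with
\[ |U_i-1|\le C,\qquad\big|[U_1,U_2]\cdots[U_{2g-1},U_{2g}]-e^{2\pi im/N}\big|\le C/\lambda, \]
where $m=\pm c\cdot B\neq0$. Fix $N$ and let $\lambda\to\infty$. Since $U(N)$ is compact, we get matrices with $|U_i-1|\le C$ which satisfy the relation exactly. For large $N$ this contradicts Lemma~\ref{matrices}. \qed

\begin{remark}
Symplectic forms on $S^2$-bundles over surfaces are classified up to diffeomorphism by their cohomology classes \cite{LM}. So a symplectic $4$-manifold homotopy equivalent to $T^2\x S^2$ is in fact symplectomorphic to $T^2\x S^2$ with a product form.
\end{remark}

\begin{remark}
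The symplectic form entered the two halves of the proof in different ways. In Theorem~\ref{instantons}, it supplied an odd Seiberg--Witten invariant at an extreme point of the isotropic set $\B$, and it made the moduli spaces of all classes outside $\B$ empty. In Proposition~\ref{section}, we needed the curves themselves, in order to lift them to covers. The argument therefore leaves open the existence of exotic smooth structures on $T^2\x S^2$ which carry no symplectic form.
\end{remark}

\end{document}
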